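# The limiting spectral law of the non-backtracking matrix of a sparse random graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $d>1$, we prove that the eigenvalue distribution of the non-backtracking matrix of $G(n,d/n)$ converges. The limit is the Brown measure of the non-backtracking operator of the Poisson Galton–Watson tree. Equivalently, the poles of the Ihara zeta function equidistribute. The result extends to supercritical block models with positive connection rates. We also prove that the whole circle $|z|=\sqrt d$ lies in the support of the limit.

## 1. Introduction

The non-backtracking matrix $B$ of a graph $G=(V,E)$ is indexed by oriented edges. Its entry $B_{ef}$ is $1$ if $f$ starts where $e$ ends and is not the reversal of $e$, and is $0$ otherwise. For finite $G$, the Ihara zeta function and the empirical spectral distribution are

$$\zeta_G(u)=\det(I-uB)^{-1},\qquad \mu_G=\frac1{2|E|}\sum_{\lambda\in\operatorname{spec}B}\delta_\lambda .$$

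Does $\mu_G$ converge for $G=G(n,d/n)$ with $d$ fixed? Since $B$ is not normal, local convergence of the graphs does not answer this. For $d\le1$ the limit is $\delta_0$, because almost all edges lie in tree components. To our knowledge, existence of the limit was not known for any $d>1$.

### Previous results

- Lenz, Pogorzelski and Schmidt [LPS] expressed the zeta function of an infinite measure graph as a determinant in a von Neumann algebra, and proved that it is continuous under local convergence. Their continuity theorem needs a degree bound $D$ and holds on the pole-free disc $|u|<1/(D-1)$.
- Saade, Krzakala and Zdeborová [SKZ] computed a limiting density for fixed $d$ by the non-rigorous cavity method, with boundary $|z|=\sqrt d$.
- Wang and Wood [WW] found the rescaled limit for $G(n,p)$ when $np/\log n\to\infty$.
- For fixed $d>1$, Bordenave, Lelarge and Massoulié [BLM] proved that, with high probability,
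$$\lambda_1=d+o(1),\qquad|\lambda_2|\le\sqrt d+o(1).\tag{1}$$
McKenzie [M] recently proved $|\lambda_k|\ge\sqrt d-o(1)$ for each fixed $k$.
- For adjacency matrices of sparse *directed* graphs, limit laws were proved by Sah, Sahasrabudhe and Sawhney [SSS] (independent entries) and by He and Huang [HH] (regular digraphs). Coste and Zhu [CZ] found the outer radius of the law in [SSS].

### New results

Fix $0<a\le b$ and $\rho>1$. Let $P_n=(p_{xy})$ be a symmetric $n\times n$ matrix with entries in $[a/n,b/n]$ and largest eigenvalue at least $\rho$. Let $G_n$ contain each edge $xy$, $x\ne y$, independently with probability $p_{xy}$. Assume that $G_n$ converges locally in probability to a random rooted graph $(T,o)$. Then $T$ is a unimodular tree, and its root degree has all moments. Put $\bar d=\mathbb E\deg o$.

This covers $G(n,d/n)$ for $d>1$, and every supercritical stochastic block model with fixed positive rates and convergent block proportions.

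Let $\mu_T$ be the Brown measure of the non-backtracking operator of $T$, defined in §2, and put

$$\Psi(u)=\bar d\int\log|1-uz|\,d\mu_T(z).$$

**Theorem 1.** *The measures $\mu_{G_n}$ converge weakly in probability to $\mu_T$. Moreover, for every $R>0$,*

$$\mathbb E\int_{|u|\le R}\Big|\frac1n\log|\zeta_{G_n}(u)|+\Psi(u)\Big|\,d^2u\longrightarrow0 .$$

Write $\mu_d$ for $\mu_T$ when $T$ is the Poisson$(d)$ Galton–Watson tree. This is the limit for $G(n,d/n)$, and also for the block models above in which every block has mean degree $d$.

**Theorem 2.** *For every $d>1$,*

$$\{|z|=\sqrt d\}\subset\operatorname{supp}\mu_d\subset\{|z|\le\sqrt d\}.$$

*Hence any fixed neighbourhood of any point of this circle contains linearly many eigenvalues, with high probability.*

Together with Theorem 1, McKenzie's determinant estimate on the real axis would give the outer radius of the support. The rest of the circle needs another argument because, unlike in [CZ], there is no rotational symmetry.

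### Method

We start from the idea of [LPS]: the Ihara determinant belongs to the von Neumann algebra of the local limit and should be continuous. We carry that continuity into the region containing the poles. The obstacle, as in Girko's Hermitization, is small singular values.

From [SSS] we borrow the use of unique neighbours, and a random walk that restores omitted singular values as the graph is revealed. Independent rows are not available here. Instead we insert paths of random length. A path of length $\ell$ acts as one edge of weight $u^\ell$. After clearing a denominator, all minors are quadratic in this weight, so at most two lengths can cause cancellation. A pigeonhole argument over scales then removes the need for an a priori regularity estimate on the limit.

Throughout, $n$ is large and "whp" means with probability $1-o(1)$. Positive constants $c,C$ may change from line to line.

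## 2. The determinant formula on the limit tree

For vertices $x,y$, possibly equal, and $w\neq\pm1$, put

$$
\begin{aligned}
h_{xy}(w)&=\frac{w^2(e_xe_x^T+e_ye_y^T)-w(e_xe_y^T+e_ye_x^T)}{1-w^2}\\
&=\frac{w\,(e_x-e_y)(e_x-e_y)^T}{2(1-w)}-\frac{w\,(e_x+e_y)(e_x+e_y)^T}{2(1+w)} .
\end{aligned}\tag{2}
$$

With $A$ the adjacency matrix and $\operatorname{Deg}$ the degree matrix, define the complex symmetric matrix

$$H_G(u)=I+\sum_{xy\in E}h_{xy}(u)=\frac{I-uA+u^2(\operatorname{Deg}-I)}{1-u^2}.$$

The bounded equivariant operators on $\ell^2(V(T))\oplus\ell^2(\vec E(T))$ form a von Neumann algebra (see [AL, §5] and [LPS]). It has the finite trace

$$\tau(X)=\mathbb E\Big[X_{oo}+\sum_{e\text{ starting at }o}X_{ee}\Big].$$

We use two facts from [HS, §2]. First, the affiliated operators with $\tau(\log^+|X|)<\infty$ form an algebra on which the Fuglede–Kadison determinant $\operatorname{Det}X=\exp\tau(\log|X|)$ is multiplicative. Second, each such operator has a Brown measure. The operators below qualify because $\tau(X^*X)<\infty$. For an operator on one summand we restrict $\tau$ to that summand. The Brown measure of $B_T$ is then the probability measure satisfying

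$$\log\operatorname{Det}(z-B_T)=\bar d\int\log|z-\lambda|\,d\mu_T(\lambda)\qquad(z\in\mathbb C).$$

Let $(S_-g)(e)$ and $(S_+g)(e)$ be the values of $g$ at the start and the end of $e$, and let $J$ reverse edges. Then $B=S_+S_-^*-J$. The two Schur complements of

$$\begin{pmatrix}I&S_-^*\\ uS_+&I+uJ\end{pmatrix}$$

are $I-uB$ and $H(u)$. A block unitriangular operator is conjugate to its inverse by $\operatorname{diag}(I,-I)$, so it has determinant one. Also, $J$ is a self-adjoint unitary of trace zero. For $u\ne\pm1$ we obtain the Ihara–Bass formula and its analogue on $T$:

$$\det(I-uB)=(1-u^2)^{|E|}\det H_G(u),\qquad \Psi(u)=\frac{\bar d}2\log|1-u^2|+f(u),\tag{3}$$

where $f(u)=\log\operatorname{Det}H_T(u)$.

List the singular values of an $n\times n$ matrix $H$ in increasing order, $\sigma_1\le\dots\le\sigma_n$. For $0<\eta<1$ set

$$F_\eta(H)=\frac1n\sum_i\log\max(\sigma_i,\eta),\qquad f_\eta(u)=\tau\big(\log\max(|H_T(u)|,\eta)\big).$$

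Then $f_\eta\downarrow f$ as $\eta\downarrow0$. For real phases $\theta_{xy}=-\theta_{yx}$, let $H^\theta$ have entries $e^{i\theta_{xy}}H_{xy}$.

**Lemma 3.** *Let deterministic $n$-vertex graphs $\Gamma_n$ converge locally to $(T,o)$, with $\sum_x(\deg x)^2=O(n)$. If $u_n\to u\ne\pm1$, then for arbitrary phases $\theta_n$,*

$$F_\eta\big(H^{\theta_n}_{\Gamma_n}(u_n)\big)\to f_\eta(u).$$

*In particular, $f_\eta$ is continuous away from $\pm1$.*

*Proof.* Delete all edges at vertices of degree greater than $M$. The resulting matrices are uniformly bounded, and the moments of $H^*H$ are averages of local functions. On a ball that is a tree, the phases can be removed by a diagonal unitary conjugation. So these moments converge to those of the truncated tree.

The truncation has normalized rank $O(1/M)$, both on $\Gamma_n$ and on $T$. It therefore changes the distribution functions of the singular values by $O(1/M)$. Hence the untruncated distributions converge weakly. Their second moments are bounded, which gives convergence of $F_\eta$. Convergence for every sequence $u_n\to u$ forces the limit to be continuous. ∎

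We also need a crude bound. On a fixed disc, both $\log|1-u\lambda|$ and $\log|u-\lambda|$ have $L^2(d^2u)$ norm at most $C(1+|\lambda|^2)$. Schur's inequality gives $\sum_\lambda(1+|\lambda|^2)\le\sum_x(\deg x)^2$. So for every finite graph, on that disc,

$$\big\|\log|\det(I-uB)|\big\|_{L^2}+\big\|\log|\det(u-B)|\big\|_{L^2}\le C\sum_x(\deg x)^2.\tag{4}$$

## 3. Small sets of vertices

Put $\Lambda(r)=\log(en/r)$. The function $r\Lambda(r)$ increases on $(0,n]$. Write $\deg U=\sum_{x\in U}\deg x$.

Let $\Gamma$ be a graph on $[n]$ and $U\subset[n]$. A *twig* of $U$ is a component of $\Gamma-U$ that is a tree and is joined to $U$ by exactly one or two edges. A *link* of $U$ is an edge inside $U$ or a twig joined by two edges.

Given $\delta$ and $C_0$, call $\Gamma$ *tame* if the following hold for every set $U$ of size $r\ge1$:

- **(T1)** $\deg U\le C_0r\Lambda(r)$.
- **(T2)** If $r\le\delta n$, the twigs of $U$ have at most $C_0r\Lambda(r)$ vertices in total.
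- **(T3)** If $r\le\delta n$, then $U$ has at most $1.05\,r$ links.

**Lemma 4.** *There are $\delta\in(0,1)$ and $C_0$, depending only on $a,b,\rho$, with the following property. Let $V_0\subset[n]$ be deterministic, with $|V_0|\ge(1-\delta)n$. Then whp every graph obtained from $G_n$ by deleting all edges at some set of vertices outside $V_0$ is tame.*

*Proof.* The number $X$ of edges meeting a given $r$-set satisfies $\mathbb Ee^X\le e^{2br}$. Also $\binom nr\le e^{r\Lambda(r)}$ and $\sum_{r=1}^ne^{-r\Lambda(r)}=o(1)$. A union bound gives (T1).

*Counting trees.* Let $\psi$ be the Perron vector of $P_n$, with maximum $1$. Its entries are at least $a/b$. Choose $\alpha>0$ small, and then $\vartheta>1$ close to $1$ and $\gamma>0$ small, so that

$$\vartheta^2e^{2b\gamma-\alpha\rho t}\le1-\alpha t\qquad(a/b\le t\le1).$$

Put $\omega_x=\exp(2b\gamma-\sum_yp_{xy})$ and $q_x=1-\alpha\psi_x$. Then $\vartheta^2\omega_x\exp(\sum_yp_{xy}q_y)\le q_x$.

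Give a tree $Y$ on a subset of $[n]$ the weight $\prod_{e\in E(Y)}p_e\prod_{y\in Y}\vartheta^2\omega_y$. Let $t_x^{(h)}$ be the total weight of trees rooted at $x$ of height at most $h$. Decomposing at the root gives

$$t_x^{(h+1)}\le\vartheta^2\omega_x\exp\Big(\sum_yp_{xy}t_y^{(h)}\Big).$$

By induction, the trees containing $x$ have total weight at most $q_x\le1$.

*Counting patterns.* A *pattern* consists of a set $U$ of size $r\ge1$, some edges inside $U$, and disjoint trees outside $U$, each joined to $U$ by one or two edges. Let $s$ be the number of tree vertices and $m$ the number of links. The pattern *occurs* if $r+s\le\gamma n$, its edges belong to $G_n$, and no tree vertex has a neighbour in $V_0$ outside the pattern. This has probability at most $\prod p_e\prod\omega_x$, with products over its edges and its tree vertices.

Fix $U$, and multiply this bound by $\vartheta^s$. The possible singly joined trees then have total weight at most $br$. The possible links have total weight at most $Cr^2/n$. Indeed, a second joining edge contributes a factor at most $|Y|rb/n$, and $|Y|\le C\vartheta^{|Y|}$. Summing over occurring patterns with given $r$ and $m$,

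$$\mathbb E\sum\vartheta^s\le\binom nr e^{br}\frac{(Cr^2/n)^m}{m!}.\tag{5}$$

Sum over $m$ and apply Markov's inequality. For large $C_0$, whp every occurring pattern satisfies

$$s\le C_0r\Lambda(r).\tag{6}$$

For $m=\lfloor1.05r\rfloor+1$ and $r/n$ small, (5) is at most $(C(r/n)^{0.05})^r$. So for small $\delta$, whp no occurring pattern has $r\le\delta n$ and this value of $m$. We also require $\delta\le\gamma/2$ and $C_0\delta\log(e/\delta)<\gamma/5$.

*Removing the size restriction.* Let $\Gamma$ be one of the graphs in the statement, and let $|U|\le\delta n$. Vertices in twigs are not isolated, so they retain all their edges to $V_0$. Hence $U$, with any of its inner edges and any family of twigs of total size at most $\gamma n/2$, is an occurring pattern.

It follows that the twigs of size at most $\gamma n/4$ have total size less than $\gamma n/5$. Otherwise we could greedily select a family of total size in $[\gamma n/5,\gamma n/2]$, contradicting (6).

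There is no larger twig. If there were, root it at the end of a joining edge, and take a lowest vertex $v$ whose subtree has more than $\gamma n/4$ vertices. Let $U'$ consist of $v$ and the one or two neighbours of the twig. The subtrees at the children of $v$ are twigs of $U'$. Each has size at most $\gamma n/4$, and their total size exceeds $\gamma n/5$. This contradicts the previous paragraph.

So the size restriction always holds, and (T2) and (T3) follow. ∎

## 4. Approximate null vectors spread out

In §§4–6, fix a closed disc $\mathcal D\subset\{u:u\neq0,\ |u|\ne1\}$. Constants may depend on $a,b,\rho,\mathcal D$ and are uniform in $u\in\mathcal D$. Write $H=H_\Gamma(u)$.

**Lemma 5.** *Let $Y$ be a twig, a tree component or a unicyclic component of $\Gamma$. Its principal submatrix $H[Y]$ is invertible, and $\|H[Y]^{-1}\|\le e^{C|Y|}$.*

*If $Y$ is not a link, the Schur complement of $H[Y]$ is $H_{\Gamma-Y}(u)$. If $Y$ is a link joining $x$ to $y$ by a path of length $\ell$, it is $H_{\Gamma-Y}(u)+h_{xy}(u^\ell)$.*

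*Proof.* Consider matrices $I+\sum_eh_e(w_e)$ of weighted multigraphs. Direct calculation from (2) gives the following rules for eliminating one vertex.

- A leaf with edge weight $w$ has pivot $(1-w^2)^{-1}$, and its edge disappears.
- A vertex with two edges of weights $w,w'$ has pivot $\frac{1-w^2w'^2}{(1-w^2)(1-w'^2)}$, and the edges merge into one of weight $ww'$.
- An isolated vertex has pivot $1$. A vertex carrying only a loop of weight $w$ has pivot $\frac{1-w}{1+w}$.

Eliminate leaves first, and then proceed along the remaining path or cycle. This gives the stated Schur complement. In each step $w$ is a positive power of $u$ and $w'=u$, so all pivots are bounded away from zero. Thus $|\det H[Y]|\ge e^{-C|Y|}$. Since $\deg Y\le2|Y|$, Hadamard's inequality bounds every cofactor by $\prod_{x\in Y}C(1+\deg x)\le e^{C|Y|}$. ∎

**Proposition 6.** *There is $C_1$ such that the following holds with $\beta_k=\exp(-C_1\Lambda(k)^2)$. Let $\Gamma$ be tame and $1\le k\le n$. If an $n\times k$ matrix $Z$ satisfies $Z^*Z\succeq I$ and $\|HZ\|\le\beta_k$, then at least $\delta n/5$ rows of $Z$ have norm at least $\beta_k$.*

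*Proof.* Multiplying on the right by the contraction $(Z^*Z)^{-1/2}$, we may assume $Z^*Z=I$. Denote the rows by $z_x$, and write $\Lambda=\Lambda(k)$ and $\beta=\beta_k$. Every row of $HZ$ has norm at most $\beta$. The constant $C_1$ is chosen last.

Let $K$ be the set of vertices of degree at least three in the 2-core of $\Gamma$. Call the components of $\Gamma-K$ *pieces*. Each piece is a twig of $K$, a tree component or a unicyclic component. The links of $K$ form a multigraph on $K$ of minimum degree at least three, with loops counted twice.

Let $X_R$ consist of the vertices that have degree greater than $R$, or that lie in or next to a piece of size greater than $R$. For $R$ above some constant,

$$|X_R|+\deg X_R\le Cne^{-cR}.\tag{7}$$

To see this, take any $j\le\delta n/2$ pieces. Apply (T2) to the set containing the neighbours of those that are twigs, and one vertex from each of the others, chosen on the cycle if there is one. The pieces have total size at most $Cj\Lambda(j)$. If each has size greater than $R$, then $j\le ne^{1-R/C}$. For large $R$ this is less than $\lfloor\delta n/2\rfloor$, so it bounds the number of all such pieces. Their total size is thus at most $Cne^{-cR}$, and each has at most two neighbours. By (T1), at most $ne^{1-R/C_0}$ vertices have degree greater than $R$. One more use of (T1) gives (7).

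Put $K(t)=\{x\in K:|z_x|\ge t\}$.

*Step 1: a starting set.* We have $|z_x|\le1$ and $\sum|z_x|^2=k$. So at least $k/2$ vertices satisfy $|z_x|^2\ge k/(2n)$, and hence $|z_x|\ge e^{-\Lambda}$. Choose $R=O(\Lambda)$ with $|X_R|\le k/4$. On a piece $Y$ of size at most $R$, with neighbour set $\partial Y$, Lemma 5 gives

$$\max_Y|z_x|\le e^{CR}\big(\beta+\max_{\partial Y}|z_x|\big).$$

Take $t_0=\frac12e^{-\Lambda-CR}$. We may assume $\beta<t_0$. Then at least $k/4$ vertices lie in $K(t_0)$ or in an adjacent piece of size at most $R$. By (T1), $r=|K(t_0)|$ satisfies

$$k/4\le r+RC_0r\Lambda(r)\le C\Lambda\sqrt{rn}.$$

Therefore $r\ge ne^{-C\Lambda}$.

*Step 2: growth.* Choose a new $R=O(\Lambda)$ with $\deg X_R\le r/100$. We claim that there is $\kappa=e^{-O(\Lambda)}<1$ such that

$$t\le t_0,\quad\kappa t\ge\beta,\quad|K(t)|\le\delta n/5\quad\Longrightarrow\quad|K(\kappa t)|>1.2\,|K(t)|.\tag{8}$$

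Write $U=K(t)$ and $U'=K(\kappa t)$. For $y\in K\setminus X_R$, eliminate the adjacent pieces by Lemma 5. This gives

$$\Big|z_y+\sum_{\text{links }xy\text{ at }y}\big(h_{xy}(u^{\ell})Z\big)_y\Big|\le e^{CR}\beta,$$

where $\ell\le R+1$ is the length of the link. There are at most $R$ terms. Their coefficients are bounded, and the off-diagonal ones have modulus at least $e^{-CR}$.

Suppose that such a $y$ lies outside $U'$ and is linked to $U$. Then it has at least two links to $U'$. Otherwise the last inequality would give $e^{-CR}t\le(CR+e^{CR})\kappa t$, which fails for suitable $\kappa$.

Select three half-edges of the link multigraph at each vertex of $U$. At most $|U|/100$ of them lead to $X_R$. Let $m_1$ of them lead to $U'$. Let $m_2$ of them lead to $K\setminus(X_R\cup U')$, and let $N$ be the set of vertices these reach. Then $m_1+m_2\ge2.99|U|$ and $|N|\le3|U|$. The number of links of $U'\cup N$ is at least

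$$\frac{m_1}2+\max(m_2,2|N|)\ge\frac{m_1+m_2}2+|N|\ge1.49|U|+|N|.$$

If $|U'|\le1.2|U|$, then $|U'\cup N|\le\delta n$. By (T3), the number of links is then at most $1.05(1.2|U|+|N|)\le1.41|U|+|N|$. This contradiction proves (8).

After $O(\Lambda)$ applications of (8), we reach $|K(t)|>\delta n/5$ with $t\ge e^{-C\Lambda^2}$. For large $C_1$, the condition $\kappa t\ge\beta$ holds throughout. ∎

## 5. Inserting one path

For an $n\times n$ matrix $H$, define

$$D_k(H)=\sigma_{k+1}\cdots\sigma_n=\|{\wedge^{n-k}H}\|,\qquad M_k(H)=\max_{0\le i\le k}\log D_i(H),$$

with $D_k=1$ for $k\ge n$. In particular, $M_0=\log|\det H|$.

Fix $L\ge5$ and $V_0\subset[n]$ with $|V_0|\ge(1-\delta/10)n$. Suppose that $v_1,\dots,v_L\notin V_0$ are isolated in $\Gamma$. For $x,y\in V_0$ and $2\le j\le L$, form $\Gamma'$ by adding the path $v_1\cdots v_L$ and the edges $xv_1$ and $yv_j$. Put $H=H_\Gamma(u)$ and $H'=H_{\Gamma'}(u)$. Constants with subscript $L$ may also depend on $L$.

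**Lemma 7.**

(a) *For all $k,x,y,j$, we have $M_k(H')\le M_{k+2}(H)+C_L$ and $M_k(H)\le M_{k+2}(H')+C_L$.*

(b) *For each $k,x,y$, all but at most two values of $j$ satisfy $M_k(H')\ge M_k(H)-C_L$.*

(c) *Suppose that $\Gamma$ is tame and $1\le k\le n$. For at least $(\delta n/10)^2$ pairs $(x,y)$, all but at most two values of $j$ satisfy*

$$M_{k-1}(H')\ge M_k(H)-C_L\Lambda(k)^2.$$

*Proof.* Put $H_w=H+h_{xy}(w)$. By Lemma 5 and block elimination, $H'=Q_1H_{u^{j+1}}Q_2$. Here $\|Q_i^{\pm1}\|\le C_L$, and each $Q_i$ is the identity outside at most $L+2$ coordinates. So for every $k$, the numbers $D_k(H')$ and $D_k(H_{u^{j+1}})$ agree up to a factor $C_L$.

For a rank-one perturbation,

$$\wedge^m(H+gg'^T)=\wedge^mH+\varepsilon_g(\wedge^{m-1}H)\iota_{g'},$$

where exterior multiplication $\varepsilon_g$ and contraction $\iota_{g'}$ have norms at most $|g|$ and $|g'|$. Hence $D_k(H+gg'^T)\le D_k(H)+|g||g'|D_{k+1}(H)$. Applying this twice, using (2), proves (a).

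The same identity and (2) show that $\mathcal P_k(w)=(1-w^2)\wedge^{n-k}H_w$ is a matrix polynomial of degree at most two. The points $u^3,\dots,u^{L+1}$ are separated uniformly on $\mathcal D$. Lagrange interpolation at any three of them shows that all but at most two $j$ satisfy

$$D_k(H')\ge c_L\big(\|\mathcal P_k(0)\|+\|\mathcal P_k'(0)\|\big).\tag{9}$$

Applying (9) at an index attaining $M_k(H)$ proves (b).

For (c), put $\beta=\beta_k$. If $M_{k-1}(H)\ge M_k(H)+\log(\beta^2/4)$, then (b) suffices. Otherwise $M_k(H)=\log D_k(H)>-\infty$ and $\sigma_k<\beta^2/4$.

By Takagi's factorization, there is a unitary matrix $[Z,W]$, where $Z$ has $k$ columns, with

$$[Z,W]^TH[Z,W]=\operatorname{diag}(\sigma_1,\dots,\sigma_n).$$

Put $\mathcal R=W\operatorname{diag}(\sigma_{k+1}^{-1},\dots,\sigma_n^{-1})W^T$. Then $\|HZ\|=\sigma_k$ and $\|H\mathcal R\|\le1$.

By Proposition 6, at least $\delta n/10$ vertices $x\in V_0$ have $|z_x|\ge\beta$, where $z_x=Z^Te_x$. Fix one. Put $\xi=\bar z_x/|z_x|$ and $g=Z\xi$, so that $g_x=|z_x|$. For a unit vector $\nu\in\mathbb C^k$, put $g'=Z\nu$ and

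$$\Phi(w)=\det\big([g,W]^TH_w[g',W]\big).$$

This is a matrix coefficient of $\wedge^{n-k+1}H_w$ between unit vectors, so $|\Phi'(0)|\le\|\mathcal P'_{k-1}(0)\|$. At $w=0$ the matrix inside the determinant is diagonal. Differentiating gives

$$-\Phi'(0)=D_k(H)\big(g_xg'_y+g_yg'_x+2(g^THg')\mathcal R_{xy}\big)=D_k(H)\,g_x\,(Y\nu)_y,$$

where

$$Y=Z(I+\xi\xi^*)+\frac2{g_x}\,\mathcal Re_x\,(g^THZ).$$

The matrix $Y$ does not depend on $y$. Its two summands have orthogonal ranges, so $Y^*Y\succeq I$. Moreover,

$$\|HY\|\le2\sigma_k+2\sigma_k/\beta\le\beta.$$

Apply Proposition 6 again. For at least $\delta n/10$ vertices $y\in V_0$, row $y$ of $Y$ has norm at least $\beta$. For each of them, a suitable $\nu$ gives $\|\mathcal P'_{k-1}(0)\|\ge\beta^2D_k(H)$. Now (9), at index $k-1$, proves (c). ∎

## 6. The small singular values

Fix disjoint sets $V_1,\dots,V_L\subset[n]$, each of size $\lfloor\delta n/(10L)\rfloor$, and let $V_0$ be the remaining vertices. A *slider* is a component of $G_n-V_0$ with two properties:

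- it is a path $v_1\cdots v_L$ with $v_i\in V_i$;
- it has exactly two edges to $V_0$, of the form $xv_1$ and $yv_j$ with $j\ge2$.

There are at least $c_Ln^{L+2}$ possible sliders with attachments. Each is present with probability at least $(a/n)^{L+1}(1-b/n)^{Ln}$. Changing one edge changes the number of sliders by at most two, so the Efron–Stein inequality bounds its variance by $O(n)$. Thus whp there are at least $\epsilon_Ln$ sliders, for some $\epsilon_L\in(0,1/3)$.

Order the sliders by the label of $v_1$. Let $G^{(s)}$ be $G_n$ with all edges meeting the first $s$ sliders deleted (all sliders, if there are fewer). Put $H^{(s)}=H_{G^{(s)}}(u)$. By Lemma 4, whp all the graphs $G^{(s)}$ are tame.

Condition on $G_n-V_0$, on which of its components are sliders, and on all edges not meeting a slider. The triples $(x,y,j)$ of the sliders are then independent. Their laws are proportional to

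$$\frac{p_{xv_1}}{1-p_{xv_1}}\cdot\frac{p_{yv_j}}{1-p_{yv_j}}.$$

So each law is within a factor $A_0=(2b/a)^2$ of the uniform law.

Restore the sliders one at a time. At each step, conditionally on the past and for any $k$ determined by it:

- the inequality in Lemma 7(b) fails with probability at most $\pi=2A_0/(L-1)$;
- if the current graph is tame and $1\le k\le n$, the inequality in Lemma 7(c) holds with probability at least $p=\delta^2/(200A_0)$.

The point is that $p$ does not depend on $L$, while $\pi\to0$ as $L\to\infty$.

**Lemma 8.** *There are $c_*,A_1>0$, independent of $L$, such that the following holds for all large fixed $L$. Let $s\ge n^{3/4}$ and $s'\ge0$ be integers with $s+s'\le\epsilon_Ln$. With probability at least $1-A_1/L-o(1)$,*

$$M_0(H^{(s')})\ge M_{\lceil c_*s\rceil}(H^{(s'+s)})-C_Ls\Lambda(s)^2.$$

*Proof.* Take $L$ with $3\pi\le p/4$, and choose $c_*\in(0,1/4)$ with $4^{c_*}(1-p/4)<1$. Work under the conditioning above, with enough sliders. For $0\le t\le s$, put

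$$H_t=H^{(s'+s-t)},\qquad g_t=2c_*\big(s-t-\lfloor\sqrt n\rfloor\big)_+ .$$

Start a walk at $X_0=\lceil c_*s\rceil\le g_0$. Given $X_t=k$, define the next step as follows.

- If $k>g_t$, and either the inequality in Lemma 7(c) holds or the current graph is not tame, move to $k-1$.
- Otherwise, stay at $k$ if the inequality in Lemma 7(b) holds, and move to $k+2$ if it fails.

Always $0\le X_t\le3s\le n$. When all the graphs are tame, Lemma 7 gives

$$M_{X_{t+1}}(H_{t+1})\ge M_{X_t}(H_t)-C_L\Lambda(\max(g_t,1))^2.$$

These losses sum to at most

$$C_L\Big(\sqrt n\,\Lambda(1)^2+\sum_{i=1}^s\Lambda(2c_*i)^2\Big)\le C_L's\Lambda(s)^2.$$

It remains to bound $\mathbb P(X_s>0)$.

Put $\lambda=1-p/2+3\pi\le1-p/4$. An upward step has conditional probability at most $\pi$. When $X_t>g_t$, a downward step has conditional probability at least $p$. Whether or not $X_t>g_t$, it follows that

$$\mathbb E\big[2^{X_{t+1}}\mid\text{past}\big]\le\lambda2^{X_t}+\tfrac p2\,2^{g_t}.$$

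Thus $y_t=\mathbb E\,2^{X_t-g_t}$ satisfies $y_0\le1$ and $y_{t+1}\le2^{g_t-g_{t+1}}(\lambda y_t+p/2)$. Since $4^{c_*}\lambda<1$, the sequence is bounded uniformly in $n$. During the last $\lfloor\sqrt n\rfloor$ steps we have $g_t=0$, so

$$y_s\le\frac{p/2}{1-\lambda}+o(1)\le1+\frac{12\pi}p+o(1).$$

Finally, $\mathbb P(X_s>0)\le y_s-1$. ∎

From now on, let $u$ be uniform in $\mathcal D$ and independent of $G_n$. By (3), all the $H^{(s)}$ are almost surely invertible. For invertible $H$, put

$$\Theta_k(H)=\sum_{i\le k}\log^+(1/\sigma_i).$$

Then $M_k=M_0+\Theta_k$, and $\Theta_k/k$ is nonincreasing in $k$.

**Proposition 9.** *For every $\alpha>0$ there is $\epsilon>0$ such that*

$$\limsup_n\mathbb P\big(\Theta_{\lfloor\epsilon n\rfloor}(H_{G_n}(u))>\alpha n\big)\le\alpha.$$

*Proof.* We choose an integer $m$, then $L$, and then $\epsilon\le2^{-m}\epsilon_L$. For $0\le i\le m$, put $s_i=2^i\lfloor\epsilon n\rfloor$ and $\phi_i=M_0(H^{(s_i)})$. Put $\phi=M_0(H^{(0)})$ and $\mathcal E=C_Ls_m\Lambda(s_m)^2$, with $C_L$ large.

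Apply Lemma 8 twice for each $1\le i\le m$. With probability at least $1-2mA_1/L-o(1)$, for all these $i$,

$$\phi_{i-1}\ge\phi_i+\Theta_{\lceil c_*s_i/2\rceil}(H^{(s_i)})-\mathcal E,\qquad\phi\ge\phi_i-\mathcal E.$$

Applying Lemma 7(a) $s_i$ times gives

$$\phi+\Theta_{s_0}(H^{(0)})\le\phi_i+\Theta_{3s_i}(H^{(s_i)})+\mathcal E.$$

Since $\Theta_{3s_i}\le(6/c_*)\Theta_{\lceil c_*s_i/2\rceil}$, these three inequalities imply

$$\Theta_{s_0}(H^{(0)})\le\frac6{c_*}(\phi_{i-1}-\phi_i+\mathcal E)+2\mathcal E.$$

Averaging over $i$, the differences telescope:

$$\Theta_{s_0}(H^{(0)})\le\frac{6(\phi_0-\phi_m)}{c_*m}+\Big(\frac6{c_*}+2\Big)\mathcal E.\tag{10}$$

Every $G^{(s)}$ is a subgraph of $G_n$. So (3) and (4) give $\mathbb E|\phi_i|\le Cn$, with $C$ independent of $m$, $L$ and $\epsilon$.

Choose $m$ so that the first term in (10) exceeds $\alpha n/2$ with probability at most $\alpha/2$. Choose $L$ large, with $2mA_1/L\le\alpha/2$. Finally, choose $\epsilon$ so small that the second term is at most $\alpha n/2$. ∎

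## 7. Proof of Theorem 1

Keep $u$ uniform in $\mathcal D$. Write $F_\eta=F_\eta(H_{G_n}(u))$ and $F_0=\frac1n\log|\det H_{G_n}(u)|$.

By (T1), whp the $i$th largest degree is at most $C_0\Lambda(i)$ for every $i$, and so $\sum_x(\deg x)^2\le Cn$. Applying Lemma 3 along almost surely convergent subsequences gives $F_\eta\to f_\eta(u)$ in probability. Likewise $2|E(G_n)|/n\to\bar d$ in probability.

Given $\alpha>0$, take $\epsilon$ from Proposition 9 and $\eta<e^{-2\alpha/\epsilon}$. If $\Theta_{\lfloor\epsilon n\rfloor}\le\alpha n$, then $\sigma_{\lfloor\epsilon n\rfloor}>\eta$, and hence

$$0\le F_\eta-F_0\le\alpha.$$

For $\eta'<\eta$ we have $F_0\le F_{\eta'}\le F_\eta$. Passing to the limit gives $\mathbb P(f_\eta(u)-f_{\eta'}(u)>2\alpha)\le\alpha$. Letting $\eta'\downarrow0$ gives the same bound with $f$ in place of $f_{\eta'}$. Therefore

$$\limsup_n\mathbb P\big(|F_0-f(u)|>4\alpha\big)\le2\alpha.$$

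So $F_0\to f(u)$ in probability.

Countably many admissible discs cover almost all of $\mathbb C$. By (3), $\frac1n\log|\det(I-uB)|\to\Psi(u)$ in measure for $\mathbb P\otimes d^2u$ on every bounded set. Substituting $u=1/z$ gives, in the same sense,

$$\frac1n\log|\det(z-B)|\to\bar d\int\log|z-\lambda|\,d\mu_T(\lambda).$$

The degrees have bounded fourth moments. So by (4), both sequences are bounded in $L^2$ of the product measure on bounded sets, and hence converge in $L^1$ there.

The first convergence is the assertion about $\zeta_{G_n}$. Integrate the second against the Laplacian of a function $\chi\in C_c^\infty(\mathbb C)$. This gives $\int\chi\,d\mu_{G_n}\to\int\chi\,d\mu_T$ in probability. Since $\mu_T$ is a probability measure, weak convergence in probability follows. ∎

## 8. Proof of Theorem 2

Now $T$ is the Poisson$(d)$ Galton–Watson tree. We first show that its finite approximations contain many long paths, even after a small set of vertices is removed. Paths are self-avoiding.

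**Lemma 10.** *Let $r>d^{-1/2}$. There are an integer $k\ge1$, constants $q,\epsilon,c>0$ with $r^{2k}q\ge e^4$, and graphs $\Gamma_n$ satisfying the hypotheses of Lemma 3, with the following property. For every $\ell\ge1$, all $n\ge n_0(\ell)$ and every set $W$ of at most $\epsilon n$ vertices, $\Gamma_n-W$ contains at least $cnq^\ell$ oriented paths of length $k\ell$.*

*Proof.* Fix an integer $\Delta\ge128d/(d-1)$. A *segment* is a path of length $k$ whose two ends have degree $\Delta$. Let $N_x$ count the segments starting at $x$. Let $N_x^*$ be the largest number of them that share a first edge.

In $T$, given $\deg o=\Delta$, the counts through the root edges are independent copies of $N\sim\operatorname{Bin}(Z_{k-1},\pi_1)$. Here $Z_j$ is the size of generation $j$, and $\pi_1=\mathbb P(\operatorname{Poi}(d)=\Delta-1)$. Since $\mathbb EZ_j^2\le\frac d{d-1}d^{2j}$, for large $k$ we have $\mathbb EN^2\le\frac{2d}{d-1}(\mathbb EN)^2$. The maximum of $\Delta$ copies therefore has mean at most

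$$\sqrt{\Delta\,\mathbb EN^2}\le\Delta\,\mathbb EN/8.$$

Put $q=\mathbb EN_o/8$, so that $\mathbb EN_o^*\le q$. As $q$ is a fixed positive multiple of $d^k$, we can fix $k$ large with $r^{2k}q\ge e^4$.

Let $Q_x\ge N_x$ count all paths of length $k$ containing $x$. In $G(n,d/n)$ we have $\mathbb EQ_x^2=O_k(1)$, because the union of two such paths is connected. So we can choose realizations $\Gamma_n$ converging locally to $T$ with

$$\sum_x\big(Q_x^2+(\deg x)^2\big)\le Cn.$$

They have $(4q+o(1))n$ unoriented segments, and $\sum_xN_x^*\le(q+o(1))n$. By Cauchy–Schwarz, for small $\epsilon$ at most $qn/2$ segments meet $W$. Discard those.

Call a vertex *active* if it is an end of a surviving segment. Suppose that an active $x$ has an edge $e$ such that fewer than $q$ surviving segments start at $x$ with an edge other than $e$. Then discard all segments with an end at $x$. This removes at most $q+N_x^*$ segments. Repeat as long as possible.

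Each vertex is treated at most once, so at most $(2q+o(1))n$ further segments are lost. At least $qn$ survive. By Cauchy–Schwarz, at least $q^2n/C$ vertices are active.

From every active vertex, concatenating surviving segments gives at least $q^\ell$ non-backtracking walks of length $k\ell$ that avoid $W$. For all but $o(n)$ starting vertices, the ball of radius $k\ell$ is a tree, so these walks are paths. ∎

*Proof of Theorem 2.* The second inclusion follows from (1) and Theorem 1.

For fixed $m\ge1$ we have $\mathbb E\operatorname{tr}B^m=O(1)$. Indeed, a closed non-backtracking walk spans a graph with at least as many edges as vertices. By (1) the spectra are bounded whp, so Theorem 1 gives $\int z^m\,d\mu_d=0$. Hence $\Psi=0$ on $|u|<d^{-1/2}$.

Suppose that some $z_0$ with $|z_0|=\sqrt d$ lies outside the support. Let $\Omega$ be the union of the disc $|u|<d^{-1/2}$ and a small open disc around $1/z_0$. Then $\Omega$ is simply connected and lies in the unit disc. The function $\Psi$ is harmonic on $\Omega$, so it vanishes there.

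By Schwarz's lemma, the Riemann map from the unit disc onto $\Omega$ fixing $0$ has derivative at $0$ of modulus greater than $d^{-1/2}$. Rescaling its argument slightly gives a map $\varphi$ into $\Omega$, holomorphic near the closed unit disc, with

$$\varphi(0)=0,\qquad r:=|\varphi'(0)|>d^{-1/2}.$$

Apply Lemma 10 with this $r$. Fix a large $\ell$ and put $j=\lfloor\epsilon n/(k\ell+1)\rfloor$. Choosing paths one after another gives at least $(cnq^\ell)^j/j!\ge(cq^\ell)^j$ unordered systems of $j$ vertex-disjoint oriented paths of length $k\ell$. Also $\binom nj\le(C\ell)^j$, with $C$ independent of $\ell$. So at least

$$(cq^\ell)^j(C\ell)^{-2j}$$

of these systems have the same set $S$ of initial vertices and the same set $S'$ of final vertices.

Let $\mathcal Q(u,\theta)$ be $(1-u^2)^{|E(\Gamma_n)|}$ times the minor of $H^\theta_{\Gamma_n}(u)$ with rows $S'$ and columns $S$ deleted. Each of our systems defines a different character $\prod_{x\to y}e^{i\theta_{xy}}$ of the torus of phases, where the product runs over its arcs.

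A term in the expansion of the minor that carries this character must use every arc of the system. It then permutes the vertices off the paths. The diagonal entries are $1+O(u^2)$, and the edge entries are $-ue^{i\theta_{xy}}(1+O(u^2))$. So the unique term of lowest order fixes all those vertices. The coefficient of the character in $\mathcal Q$ is therefore $\pm u^{jk\ell}$ plus higher powers of $u$.

Parseval's identity in $(t,\theta)$, with $|t|=1$, now gives

$$\max_{|t|=1,\ \theta}|\mathcal Q(\varphi(t),\theta)|\ge r^{jk\ell}(cq^\ell)^{j/2}(C\ell)^{-j}\ge e^{j\ell},\tag{11}$$

provided $\ell$ is large.

On the other hand, the minor has modulus at most $D_j$, and $\log D_j\le nF_\eta+j\log(1/\eta)$. Put $\Psi_\eta=f_\eta+\frac d2\log|1-u^2|$. Take maximizers in (11), pass to a subsequence along which $t$ converges, and apply Lemma 3. We obtain

$$\frac{\epsilon}{2k}\le\max_{|t|=1}\Psi_\eta(\varphi(t))+\frac{\log(1/\eta)}{\ell}.$$

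Letting $\ell\to\infty$ shows that the maximum is at least $\epsilon/(2k)$ for every $\eta$. But the continuous functions $\Psi_\eta$ decrease to $\Psi=0$ on the compact set $\varphi(\{|t|=1\})$. By Dini's theorem they converge uniformly there, a contradiction. ∎
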